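\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Large deviations for the two-dimensional exclusion process\\ up to the critical asymmetry}
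\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study simple exclusion on the $N\times N$ torus at density $1/2$, with an asymmetry $\lambda\gg 1/N$ such that $\lambda^2\log N\to\kappa\in[0,\infty)$. For density perturbations of size $1/(N\lambda)$ we prove a pathwise large deviation principle at speed $\lambda^{-2}$, with matching upper and lower bounds. The rate function is the action of a viscous Burgers equation whose diffusivity along the drift is $(1+3\kappa/4\pi)^{2/3}$. For $\kappa>0$ it therefore differs from the action suggested by the formal small-noise equation. This gives a planar counterpart of the large deviations obtained by Quastel and Yau for the incompressible limit in dimension three. The main step is a fluctuation--dissipation relation that holds outside events of superexponentially small probability.
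\end{abstract}

\section{Introduction}

The large deviation theory of Kipnis, Olla and Varadhan \cite{KOV} quantifies how rarely an exclusion process disobeys its hydrodynamic equation. Take a torus of side $N$ in dimension $d$, diffusive time scaling, and an asymmetry $\lambda$ of order $1/N$. The density then follows a prescribed path with probability roughly $\exp(-N^dI)$, where $I$ is the least cost of an external field that makes the path typical. The transport coefficients entering $I$ are those of the symmetric dynamics.

A stronger asymmetry is still compatible with the diffusive time scale if the density stays within $O(1/(N\lambda))$ of $1/2$. This is the incompressible regime. For $d\ge3$ and fixed $\lambda$, Esposito, Marra and Yau \cite{EMY} showed that the density perturbation solves a viscous Burgers equation. The asymmetric current contributes to its diffusion matrix, through a fluctuation--dissipation relation \cite{LY}. Quastel and Yau \cite{QY} obtained large deviations in this regime, at speed $N^{d-2}$, for a three-dimensional lattice gas whose limit is the Navier--Stokes equation.

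These arguments need $d\ge3$. In the plane the contribution of the current diverges, like $(\log t)^{2/3}$ \cite{Yau}. It is of order one when $\lambda$ is of order $(\log N)^{-1/2}$, and we call this asymmetry critical. Cannizzaro, Gubinelli and Toninelli \cite{CGT} proved Gaussian fluctuations at the critical coupling for the stochastic Burgers equation, and listed the exclusion process in the same regime among their open problems. Gaussian limits are now known even at fixed coupling, for the Burgers equation \cite{CMT} and, by recent work of Moulard \cite{Mou}, for exclusion. These results concern typical fluctuations, which are too small to feel the macroscopic nonlinearity. As far as we know, no planar large deviation principle was available in which both the nonlinearity and the renormalised diffusivity appear.

We now describe the model. Let $\T=(\R/\Z)^2$ and $\Lambda=(N^{-1}\Z/\Z)^2$, and write $\sigma_x=1$ if $x\in\Lambda$ is occupied and $\sigma_x=-1$ otherwise. A particle at $x$ jumps to $x\pm\mathbf e_i/N$ at rate $N^2(1\pm\lambda w_i)$ if that site is empty. The process starts from the uniform measure $\nu$ on $\{-1,1\}^\Lambda$, which is invariant. We observe
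\[
u^N_t=\frac{\lambda}{N}\sum_{x\in\Lambda}\sigma_x(t)\,\delta_x ,
\]
so that a profile $u$ corresponds to the particle density $\frac12+u/(2N\lambda)$. Formally, $u^N$ solves the small-noise equation
\begin{equation}\label{e:formal}
\partial_tu=\Delta u+w\cdot\nabla(u^2)+\sqrt2\,\lambda\,\nabla\cdot\dot W ,
\end{equation}
with $\dot W$ a vector space-time white noise cut off at scale $1/N$. The question is whether $u^N$ satisfies a large deviation principle (LDP), and whether the rate function is the Freidlin--Wentzell action of \eqref{e:formal}.

The closest earlier results stay below the critical asymmetry. Jara, Landim and Tsunoda \cite{JLT} proved the law of large numbers for smooth profiles when $cN^{-1/2}(\log N)^{-1/4}\le\lambda\ll(\log N)^{-1/2}$, and Beltr\'an and Landim \cite{BL} reached low dimensions by using jumps of mesoscopic range. Moderate deviations were obtained by Gao and Quastel \cite{GQ} in the symmetric case, and by Zhao \cite{Zhao} when $\lambda$ is a negative power of $N$. For fluctuating Navier--Stokes equations, Gess, Heydecker and Wu \cite{GHW} proved large deviation bounds when the noise is too weak to renormalise the viscosity.

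We work under the following assumptions:
\begin{itemize}
\item[(H1)] $w\in\R^2$ is a unit vector, and $\lambda=\lambda_N>0$ satisfies $N\lambda\to\infty$.
\item[(H2)] $\lambda^2\log N\to\kappa\in[0,\infty)$.
\end{itemize}
Set
\begin{equation}\label{e:D}
\sd(t)=\Big(1+\frac{3t}{4\pi}\Big)^{2/3},\qquad D=\mathrm{Id}+(\sd(\kappa)-1)\,ww^{\top},\qquad \cD(h)=\int_\T\nabla h\cdot D\nabla h .
\end{equation}

\begin{theorem}\label{t:intro}
Under (H1)--(H2), $(u^N_t)_{t\le T}$ satisfies an LDP with speed $\lambda^{-2}$ and good rate function
\begin{equation}\label{e:I}
I(u)=\frac12\|u_0\|_{L^2}^2+\int_0^T\cD(h_t)\,dt ,
\end{equation}
where $h$ is determined, up to constants, by
\begin{equation}\label{e:control}
\partial_tu=\nabla\cdot D\nabla u+w\cdot\nabla(u^2)-2\,\nabla\cdot D\nabla h .
\end{equation}
The rate is $+\infty$ unless $u\in L^\infty L^2\cap L^2H^1$ and such an $h\in L^2H^1$ exists.
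\end{theorem}

\noindent
The topology is specified in Theorem \ref{t:main}. The action of \eqref{e:formal} is thus correct exactly when $\kappa=0$. At the critical asymmetry, the diffusivity and the noise are enhanced by the same matrix, while the nonlinear term keeps its coefficient. Both features are visible in the cost of sustaining a density wave.

\begin{theorem}\label{t:wave}
Let $g(x)=a\cos(k\cdot x)$ with $k\in2\pi\Z^2\setminus\{0\}$. As $N\to\infty$ and then $r\to0$, the upper and lower limits of $-\lambda^2\log\Prob(\sup_{t\le T}\|u^N_t-g\|_{H^{-2}}<r)$ both tend to
\[
\frac{a^2}{4}+\frac{Ta^2}{8}\,k\cdot Dk+\frac{Ta^4}{32}\,\frac{(w\cdot k)^2}{k\cdot Dk}.
\]
\end{theorem}

The difficulty lies in the case $\kappa>0$. Fluctuation--dissipation relations in the plane are $L^2$ statements, and we need one that survives conditioning on events of probability $N^{-C}$. We build a polynomial corrector, following the ansatz of \cite{CGT} but forcing its frequencies to be widely separated. This makes the corrector local, and makes the effect of the exclusion rule negligible. The error in the relation is then local too. A Hardy inequality, which holds from degree three on, passes the locality to the solution of the associated Poisson equation. Hypercontractivity converts locality into concentration, at a speed that beats $\log N$. Only the part of degree two is left, and it produces the Burgers nonlinearity. We do not treat the case $\lambda^2\log N\to\infty$, which includes fixed asymmetry.

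Section \ref{s:main} contains the precise statements and Section \ref{s:proof} their proofs. Technical lemmas are proved in Appendix \ref{s:app}.

\section{Main results}\label{s:main}

For $p\in2\pi\Z^2$ let $e_p(x)=e^{\ii p\cdot x}$ and $\la p\ra=1+|p|$. We write $\|u\|_{H^{-2}}^2=\sum_p\la p\ra^{-4}|u(e_p)|^2$, and $\Pi_K$ for the projection on the modes $|p|\le K$. Fix $T>0$, let $\mathbb D=D([0,T];H^{-2})$ carry the Skorokhod topology, and put
\[
\cX=C([0,T];H^{-2})\cap L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\]
Define $I(u)$ by \eqref{e:I} if $u\in\cX$ is a weak solution of \eqref{e:control} for some $h\in L^2(0,T;H^1)$, and $I(u)=+\infty$ otherwise. We write $\Prob$ for the law of the stationary particle system.

\begin{theorem}\label{t:main}
Assume (H1)--(H2). The level sets of $I$ are compact in $\mathbb D$. For every closed $F\subset\mathbb D$ and every open $O\subset\mathbb D$,
\[
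\limsup_{N\to\infty}\lambda^2\log\Prob(u^N\in F)\le-\inf_FI,\qquad
\liminf_{N\to\infty}\lambda^2\log\Prob(u^N\in O)\ge-\inf_OI .
\]
\end{theorem}

\begin{remark}
The matrix $D$ is the one found in \cite{CGT} for the Gaussian fluctuations of the stochastic Burgers equation. Their coupling vector $\mathfrak w$ corresponds to $\kappa=2|\mathfrak w|^2$.
\end{remark}

\begin{remark}
The lower bound holds at every path of finite cost. This rests on the well-posedness of \eqref{e:control} in the energy class, which we record next and prove in the appendix.
\end{remark}

\begin{lemma}\label{l:pde}
For $g\in L^2$ and $h\in L^2(0,T;H^1)$, equation \eqref{e:control} has a unique solution $U(g,h)\in\cX$ with $u_0=g$. The map $U$ is continuous into $C([0,T];L^2)$, and the level sets of $I$ are compact in $C([0,T];H^{-2})$.
\end{lemma}

\subsection{Two consequences}

For $f$ of mean zero, let $\|f\|_D^2=\sum_{p\ne0}|f(e_p)|^2/(p\cdot Dp)$.

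\begin{proposition}\label{p:appl}
Let $g$ be smooth.
\begin{itemize}
\item[(i)] The constant path $u_t\equiv g$ has cost $\frac12\|g\|_{L^2}^2+\frac T4\big(\cD(g)+\|w\cdot\nabla(g^2)\|_D^2\big)$.
\item[(ii)] If the initial spins are independent with means $\tanh(g(x)/(N\lambda))$, then Theorem \ref{t:main} holds with $\frac12\|u_0\|_{L^2}^2$ replaced by $\frac12\|u_0-g\|_{L^2}^2$ in \eqref{e:I}.
\end{itemize}
\end{proposition}

\section{Proof of the main results}\label{s:proof}

We first state the fluctuation--dissipation relation (Proposition \ref{p:corr}) and deduce Theorem \ref{t:main} from it. The corrector is constructed in Section \ref{s:corr}.

\subsection{Preliminaries}

Put $s=\lambda^{-2}$, so that $\log N\le Cs$ and $s=o(N^2)$. A sequence of events is \emph{negligible} if $\lambda^2$ times the logarithm of its probability tends to $-\infty$. A sequence of functions $F$ of the configuration \emph{vanishes} if $\{|F|>a\}$ is negligible under $\nu$ for every $a>0$.

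For a bond $b=(x,y)$ with $y=x+\mathbf e_i/N$, let $w_b=w_i$, and let $\nabla_bF$ be the change in $F$ when $\sigma_x$ and $\sigma_y$ are exchanged. The generator is
\[
\cL=N^2\sum_bc_b\nabla_b=\cS+\cA,\qquad c_b=1+\tfrac12\lambda w_b(\sigma_x-\sigma_y),\qquad \cS=N^2\sum_b\nabla_b .
\]
Its adjoint in $L^2(\nu)$ is $\cS-\cA$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$, and set
\[
\|F\|_{\pm1}^2=\la F,(1-\cS)^{\pm1}F\ra,\qquad \Gamma F=N^2\sum_b|\nabla_bF|^2 .
\]
Thus $\nu(\Gamma F)=2\la F,-\cS F\ra$.

\begin{lemma}\label{l:mart}
(a) For every set $B$ of configurations, $\Prob(\sigma(t)\in B\text{ for some }t\le T)\le CN^4\nu(B)$.

(b) If $v>0$ and $0<a\le N\sqrt v$, then for every $F$
\[
\Prob\Big(\sup_{t\le T}\Big|\int_0^t\cS F(\sigma(t'))\,dt'\Big|>a\Big)\le Ce^{-ca^2/v}+CN^4\nu(\Gamma F>v).
\]
\end{lemma}

\noindent
By (a), a function that vanishes does so uniformly along the trajectory. We will also use the Hanson--Wright inequality \cite{RV}: for every matrix $M$,
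\begin{equation}\label{e:HW}
\nu\big(|\sigma\cdot M\sigma-\operatorname{tr}M|>a\big)\le C\exp\big(-c\min\{a^2/\|M\|_{HS}^2,\ a/\|M\|_{op}\}\big).
\end{equation}

Every function can be written as $F=\sum_AF(A)\sigma_A$, where $\sigma_A=\prod_{x\in A}\sigma_x$. It has \emph{degree} $j$ if only sets of size $j$ occur, and \emph{momentum} $k$ if $F(A+x)=e_k(x)F(A)$. For a symmetric kernel $f$ on $\Lambda^j$, put
\[
\iota f=N^{-j}\sum_{x_1,\dots,x_j\ \mathrm{distinct}}f(x_1,\dots,x_j)\,\sigma_{x_1}\cdots\sigma_{x_j}.
\]
Kernels carry the Fock inner product $\la f,f'\ra=j!\,N^{-2j}\sum f\bar f'$, with the sum over all of $\Lambda^j$. We identify the symmetrisation of $e_{p_1}\otimes\dots\otimes e_{p_j}$ with the monomial $z_{p_1}\cdots z_{p_j}$. Momenta are taken modulo $2\pi N$ and represented in $(-\pi N,\pi N]^2$. We write $X(\varphi)=N^{-1}\sum_x\varphi(x)\sigma_x$ and $X_p=X(e_p)=\iota z_p$, so that $u^N=\lambda X$.

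Let $a_xf=jf(x,\cdot)$ and $d_b=N(a_y-a_x)$. Write $F=F_0+\sigma_xF_1+\sigma_yF_2+\sigma_x\sigma_yF_3$, with the $F_i$ independent of $\sigma_x,\sigma_y$. Then $\nabla_bF=(\sigma_x-\sigma_y)(F_2-F_1)$, and hence $\cA F=\lambda N^2\sum_bw_b(1-\sigma_x\sigma_y)(F_2-F_1)$. So $\cA=\cA_++\cA_-$, where $\cA_+$ raises the degree by one and $\cA_-=-\cA_+^*$. Moreover
\begin{equation}\label{e:forms}
\la-\cS\iota f,\iota f'\ra=N^{-2}\sum_b\la d_bf,d_bf'\ra_b,\qquad
\la\cA_+\iota f,\iota f'\ra=-\lambda N^{-2}\sum_bw_b\la d_bf,a_xa_yf'\ra_b ,
\end{equation}
where $\la\cdot,\cdot\ra_b$ is the Fock product restricted to tuples of distinct points outside $\{x,y\}$.

Dropping this restriction defines the \emph{free} operators. With $\partial_p=\partial/\partial z_p$, they are
\[
\cS^0=-\sum_p\omega_pz_p\partial_p,\qquad
\cA^0_+=-\ii\lambda\sum_{p,q}\gamma(p,q)z_pz_q\partial_{p+q},\qquad
\cA^0_-=-\ii\lambda\sum_{p,q}\gamma(p,q)z_{p+q}\partial_p\partial_q ,
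\]
where $\omega_p=4N^2\sum_i\sin^2(p_i/2N)$ and $\gamma(p,q)=N\sum_iw_i(\sin(p_i/N)+\sin(q_i/N))$. We have $\omega_p\asymp|p|^2$ and $\omega_p=|p|^2(1+O(|p|^2/N^2))$. For $r=p+q$,
\begin{equation}\label{e:gamma}
|\gamma(p,q)|\le\omega_r^{1/2}\le|r|,\qquad \gamma(p,q)=w\cdot r+O\big(|r|(|p|^2+|q|^2)/N^2\big).
\end{equation}
We put $\cL^0=\cS^0+\cA^0_++\cA^0_-$, and define $\|f\|_{\pm1}$ for kernels by means of $\cS^0$. By \eqref{e:forms}, $\|\iota f\|_1\le\|f\|_1$. The next lemma compares the two settings; bounds of this kind go back to \cite{LY,LQSY}.

\begin{lemma}\label{l:chaos}
Let all degrees be at most $n$.
\begin{itemize}
\item[(a)] $\|\cA^0_\pm f\|_{-1}\le Cn\lambda\sqrt{\log N}\,\|f\|_1$, with $C$ absolute.
\item[(b)] Every $F$ equals $\iota f$ for a kernel with $\|f\|_1\le C_n\|F\|_1$, which can be taken of momentum $k$ if $F$ has momentum $k$. Moreover $\|\cA F\|_{-1}\le C_n\lambda\sqrt{\log N}\,\|F\|_1$.
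\item[(c)] Let $L\ge1$, and suppose that $f$ only involves variables $z_p$ with $|p|\le4N/L$. Then for every kernel $f'$
\[
|\la\cL\iota f,\iota f'\ra-\la\cL^0f,f'\ra|\le C_nL^{-1}\|f\|_1\|f'\|_1 .
\]
The same holds with $1-\cS$ and $1-\cS^0$ in place of $\cL$ and $\cL^0$.
\item[(d)] If $F$ only has components of degree at least three, then $\sum_A|F(A)|^2/(\operatorname{diam}A)^2\le C_n\|F\|_1^2$.
\end{itemize}
\end{lemma}

\subsection{The fluctuation--dissipation relation}

The macroscopic nonlinearity, tested against $e_k$ and cut off at frequency $K$, is
\[
B_{k,K}=-\ii\lambda\,(w\cdot k)\sum_{|p|,|k-p|\le K}X_pX_{k-p}.
\]
It has degree two, and $\lambda B_{k,K}=-\int(\Pi_Ku^N)^2\,w\cdot\nabla e_k$.

\begin{proposition}\label{p:corr}
For every $k\in2\pi\Z^2$ there are functions $G_k=\overline{G_{-k}}$ and $\Psi_k$, numbers $\alpha_k\to0$, and functions $R_k$ of degree two and momentum $k$, such that
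\begin{equation}\label{e:FD}
\cL(X_k+G_k)=-(k\cdot Dk+\alpha_k)X_k+R_k+(1-\cS)\Psi_k
\end{equation}
and the following properties hold. We extend $Y(e_k)=X_k+G_k$ by linearity.
\begin{itemize}
\item[(i)] $G_k$, $\Psi_k$ and $\Gamma\Psi_k$ vanish. So does $\Gamma Y(\varphi)-2\cD(\varphi)$, for every real trigonometric polynomial $\varphi$.
\item[(ii)] $\|R_k\|_{-1}\to0$. For every integer $K>2|k|$ and all large $N$,
\[
\max_p\ \la p\ra^{-1}\big|\la R_k-B_{k,K},\iota(z_pz_{k-p})\ra\big|\le C_k\lambda/K .
\]
\end{itemize}
\end{proposition}

For a real trigonometric polynomial $\varphi$, let $M^\varphi$ be the Dynkin martingale of $\lambda Y(\varphi)$. For $u\in\mathbb D$, put
\[
m^K_t(u,\varphi)=u_t(\varphi)-u_0(\varphi)-\int_0^tu_{t'}(\nabla\cdot D\nabla\varphi)\,dt'+\int_0^t\!\!\int_\T(\Pi_Ku_{t'})^2\,w\cdot\nabla\varphi\,dt' .
\]

\begin{proposition}\label{p:super}
For every $a>0$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\lambda^2\log\Prob\Big(\sup_{t\le T}|M^\varphi_t-m^K_t(u^N,\varphi)|>a\Big)=-\infty .
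\]
\end{proposition}

\begin{proof}
By linearity it is enough to treat $\varphi=e_k$. By \eqref{e:FD}, the difference $M^\varphi-m^K$ consists of increments of $\lambda G_k$ and of the time integrals of $\lambda\alpha_kX_k$, $\lambda(1-\cS)\Psi_k$ and $\lambda R$, where $R=R_k-B_{k,K}$. The functions $\lambda G_k$ and $\lambda\Psi_k$ vanish, and so does $\lambda\alpha_kX_k$ by Hoeffding's inequality. The integral of $\lambda\cS\Psi_k$ is handled by Lemma \ref{l:mart}(b), with threshold $a/\lambda$ and an arbitrarily small fixed $v$.

It remains to treat $R$. Since $\|B_{k,K}\|\le C\lambda K$, we have $\|R\|_{-1}\to0$. Let $\Psi=(1-\cS)^{-1}R$. By Lemma \ref{l:chaos}(b), $\Psi=\iota\psi$ with
\[
\psi=\sum_p\psi_pz_pz_{k-p},\qquad\psi_p=\psi_{k-p},\qquad\|\psi\|_1\to0 .
\]
We test $(1-\cS)\Psi=R$ against $\iota(z_pz_{k-p})$. In \eqref{e:forms} the excluded tuples form a proportion $O(N^{-2})$, and the test kernel has gradient $O(\la p\ra)$. By Cauchy--Schwarz,
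\[
\la R,\iota(z_pz_{k-p})\ra=2(1+\omega_p+\omega_{k-p})\psi_p+O(\la p\ra N^{-1}\|\psi\|_1).
\]
As $N^{-1}=o(\lambda)$, Proposition \ref{p:corr}(ii) gives $\max_p\la p\ra|\psi_p|\le C\lambda/K$ for large $N$.

Thus $\Psi$ is a quadratic form in $\sigma$ with zero diagonal, Hilbert--Schmidt norm $o(1)$ and operator norm at most $C\lambda/K$. By \eqref{e:HW}, $\nu(\lambda|\Psi|>a)\le Ce^{-caKs}$ for large $N$.

Next, $|\nabla_b\Psi|\le4N^{-2}|\sum_{x'\ne x,y}(\psi(y,x')-\psi(x,x'))\sigma_{x'}|$. We add the two missing terms and use Parseval's identity, which gives
\[
\Gamma\Psi\le C\sum_p\omega_p|\psi_p|^2|X_{k-p}|^2+C\|\psi\|_1^2 .
\]
The sum is a nonnegative quadratic form with trace $o(1)$ and operator norm at most $C\lambda^2/K^2$. By \eqref{e:HW}, $\nu(\Gamma\Psi>1/K)\le Ce^{-cKs}$ for large $N$. We now apply Lemma \ref{l:mart} with $v=1/K$, and find
\[
\Prob\Big(\lambda\sup_{t\le T}\Big|\int_0^tR\,dt'\Big|>a\Big)\le CN^4e^{-c'Ks},
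\]
where $c'>0$ does not depend on $K$. Since $\log N\le Cs$, the claim follows.
\end{proof}

\subsection{Tightness}

We obtain both bounds by identifying the limits of tilted laws, as in \cite{Mar}. Call a sequence of path measures $\Q_N$, possibly along a subsequence, \emph{admissible} if its relative entropy with respect to $\Prob$ is at most $As$ for some constant $A$. The entropy inequality \cite[Appendix 1]{KL} then gives
\begin{equation}\label{e:entropy}
\limsup_N\lambda^2\log\Prob(B_N)\le-a\quad\Longrightarrow\quad\limsup_N\Q_N(B_N)\le A/a .
\end{equation}

A \emph{test pair} $\xi=(g,h)$ consists of a real trigonometric polynomial $g$ and a step function $h$, equal to a real trigonometric polynomial $h_i$ on each interval $[t_i,t_{i+1})$ of a partition of $[0,T]$. Put
\[
J^K_\xi(u)=u_0(g)-\tfrac12\|g\|_{L^2}^2+\sum_i\big(m^K_{t_{i+1}}-m^K_{t_i}\big)(u,h_i)-\int_0^T\cD(h_t)\,dt .
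\]
Suppose that $u$ is continuous and $\sup_t\|u_t\|_{L^2}<\infty$. Then $J^K_\xi(u)$ has a limit $J_\xi(u)$ as $K\to\infty$, and $J(u)=\sup_\xi J_\xi(u)$ can be computed over a fixed countable family of test pairs. By the Riesz representation theorem, $J(u)<\infty$ if and only if $u$ solves \eqref{e:control} weakly with some control $h^u\in L^2H^1$. In that case
\begin{equation}\label{e:square}
J_\xi(u)=J(u)-\tfrac12\|g-u_0\|_{L^2}^2-\int_0^T\cD(h_t-h^u_t)\,dt,\qquad J(u)=\tfrac12\|u_0\|_{L^2}^2+\int_0^T\cD(h^u_t)\,dt .
\end{equation}
In particular $J=I$ on $\cX$.

Let $M^h$ be the martingale that has the increments of $M^{h_i}$ on $[t_i,t_{i+1})$. Let $\tau$ be the first time at which $\Gamma Y(h_i)>2\cD(h_i)+1$ for some $i$. With $\phi(x)=e^x-1-x$, the variable
\[
Z_\xi=\frac{e^{su^N_0(g)}}{\E e^{su^N_0(g)}}\exp\Big(sM^h_{T\wedge\tau}-\int_0^{T\wedge\tau}N^2\sum_bc_b\,\phi\big(\lambda^{-1}\nabla_bY(h_t)\big)\,dt\Big)
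\]
has mean one. Before time $\tau$ the arguments of $\phi$ are $O(1/(N\lambda))$, so the integrand equals $\frac s2(1+o(1))\Gamma Y(h_t)$. Also $\lambda^2\log\E e^{su^N_0(g)}\to\frac12\|g\|_{L^2}^2$. Comparing $Z_\xi^2$ with the variable built from $2g$, $2h$ and the same $\tau$, we obtain
\begin{equation}\label{e:Z2}
\E Z_\xi^2\le e^{Cs}.
\end{equation}
Propositions \ref{p:corr}(i) and \ref{p:super} give, for every $a>0$,
\begin{equation}\label{e:ZJ}
\lim_{K\to\infty}\limsup_{N\to\infty}\lambda^2\log\Prob\big(|\lambda^2\log Z_\xi-J^K_\xi(u^N)|>a\big)=-\infty .
\end{equation}

\begin{proposition}\label{p:tight}
Under an admissible sequence, $u^N$ is tight in $\mathbb D$. If it converges in law to $u$, then $u\in\cX$ and $I(u)<\infty$ almost surely. Moreover $\lambda^2\log Z_\xi$ converges in law to $J_\xi(u)$, jointly with $u^N$ and jointly for finitely many $\xi$.
\end{proposition}

\begin{proof}
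\emph{Step 1: tightness.} We have $\nu(\exp(|X(e_p)|^2/8))\le C$ for all $p$, and $\sum_{|p|>K}\la p\ra^{-4}\le CK^{-2}$. Jensen's inequality gives the first of the following bounds, and \eqref{e:HW} gives the second for large $N$:
\[
\nu\big(\|(1-\Pi_K)u^N\|_{H^{-2}}^2>a\big)\le Ce^{-caK^2s},\qquad\nu\big(\|\Pi_Ku^N\|_{L^2}^2>a\big)\le Ce^{-cas}.
\]
Here $c$ does not depend on $K$. By Lemma \ref{l:mart}(a) and \eqref{e:entropy}, the high modes are small uniformly in time as $K\to\infty$. For the same reason,
\begin{equation}\label{e:sup}
\limsup_N\Q_N\Big(\sup_t\|\Pi_Ku^N_t\|_{L^2}^2>a\Big)\le C/a\qquad\text{for large $a$, uniformly in $K$.}
\end{equation}
Outside a negligible event, $M^\varphi$ has jumps $O(\lambda/N)$ and its bracket grows at rate $O(\lambda^2)$. By Freedman's inequality \eqref{e:freed}, it oscillates by more than $a$ on some interval of length $\delta$ with probability at most $C\delta^{-1}e^{-csa^2/\delta}$, up to a negligible term. The integral terms in $m^K$ are Lipschitz in time, with a constant controlled by \eqref{e:sup}. By Proposition \ref{p:super} and \eqref{e:entropy}, each $u^N(\varphi)$ is therefore tight with continuous limits. Hence so is $u^N$.

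\emph{Step 2: the limit.} By \eqref{e:sup}, $\sup_t\|u_t\|_{L^2}<\infty$ almost surely. The map $J^K_\xi$ is continuous at continuous paths, and $J^K_\xi(u)\to J_\xi(u)$. So \eqref{e:ZJ} and \eqref{e:entropy} give the joint convergence. Markov's inequality gives $\Prob(\lambda^2\log Z_\xi>a)\le e^{-as}$. By \eqref{e:entropy}, the maximum of $J_\xi(u)$ over any finite family exceeds $a$ with probability at most $A/a$. Hence $J(u)<\infty$ almost surely.

\emph{Step 3: the energy estimate.} We use time reversal, in the spirit of \cite{GHW}. Reversing time changes $w$ into $-w$, and so does exchanging particles and holes. Their composition preserves $\Prob$, and thus preserves admissibility. By Step 2, the path $-u_{T-t}$ also has finite $J$. This means that both of
\[
\partial_tu-w\cdot\nabla(u^2)\mp\nabla\cdot D\nabla u
\]
belong to $L^2H^{-1}$. Subtracting them shows that $u\in L^2H^1$.
\end{proof}

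\subsection{Upper bound}

Let $F$ be closed, and suppose that $\Prob(u^N\in F)\ge e^{-as}$ along a subsequence. We must show that $\inf_FI\le a$. The measures $\Q_N=\Prob(\,\cdot\mid u^N\in F)$ are admissible, and for $\delta>0$
\[
\Q_N(\lambda^2\log Z_\xi>a+\delta)\le e^{as}e^{-(a+\delta)s}\to0 .
\]
By Proposition \ref{p:tight}, a limit point $u$ lies in $F\cap\cX$ and satisfies $J_\xi(u)\le a$ for all $\xi$, almost surely. Hence $I(u)\le a$. \qed

\subsection{Lower bound}

Fix a test pair $\xi=(g,h)$ and let $\Q_N=Z_\xi\Prob$. This sequence is admissible by \eqref{e:Z2} and Jensen's inequality. For any other test pair $\xi'$,
\[
\Q_N(\lambda^2\log Z_{\xi'}>\lambda^2\log Z_\xi+\delta)\le e^{-\delta s}\,\E Z_{\xi'}\to0 .
\]
So every limit point $u$ satisfies $J_\xi(u)=J(u)$. By \eqref{e:square}, $u_0=g$ and $\nabla h^u=\nabla h$. Since $u\in\cX$, Lemma \ref{l:pde} gives $u=U(g,h)$. Hence, under $\Q_N$, we have $u^N\to U(g,h)$ and $\lambda^2\log Z_\xi\to I(U(g,h))$ in probability. For an open set $O$ containing $U(g,h)$,
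\[
\Prob(u^N\in O)\ge e^{-s(I(U(g,h))+\delta)}\,\Q_N\big(u^N\in O,\ \lambda^2\log Z_\xi\le I(U(g,h))+\delta\big),
\]
and the last factor tends to one. Test pairs are dense in $L^2\times L^2H^1$, and both $U$ and the cost \eqref{e:I} are continuous on this space. The lower bound follows. With Lemma \ref{l:pde}, this reduces Theorem \ref{t:main} to Proposition \ref{p:corr}. \qed

\subsection{Construction of the corrector}\label{s:corr}

The case $k=0$ of Proposition \ref{p:corr} is trivial, because $X_0$ is conserved.

If $\kappa=0$, we take $G_k=\Psi_k=0$ and $R_k=\cA X_k=\iota(\cA^0_+z_k)$. Then $\|R_k\|_{-1}\to0$ by Lemma \ref{l:chaos}(b). The kernel $\cA^0_+z_k$ is zero on the diagonal, so $\la R_k,\iota(z_pz_{k-p})\ra=-2\ii\lambda\gamma(p,k-p)$. On the other hand,
\begin{equation}\label{e:B}
\la B_{k,K},\iota(z_pz_{k-p})\ra=-2\ii\lambda(w\cdot k)\mathbf 1_{\{|p|,|k-p|\le K\}}+O(\lambda K^2/N^2).
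\end{equation}
Where the indicator is zero we have $|p|\ge K/2$, so (ii) follows from \eqref{e:gamma}. Finally $\Gamma X(\varphi)$ has mean $2\cD(\varphi)+o(1)$, and one spin changes it by $O(N^{-2})$. By the bounded differences inequality its deviations have probability $O(e^{-cN^2})$, which gives (i).

From now on $\kappa>0$, so that $s\asymp\log N$. Set
\[
L=\exp\sqrt{\log N},\qquad\epsilon=\lambda^2\log L\to0 .
\]
We call a quantity \emph{tiny} if it is $O(L^{-c})$ for some $c>0$. It remains tiny when multiplied by a power of $\log N$. Unless we say otherwise, constants may depend on $k$ and on the degrees involved.

\subsubsection{The free problem}

For $|r|\le N/L$ define
\[
\sd_r=\sd\big(\lambda^2\log(N/\la r\ra)\big),\qquad\Omega_r=|r|^2+(\sd_r-1)(w\cdot r)^2,\qquad\cW(r)=\{p:L\la r\ra\le|p|\le N/L\}.
\]
A \emph{family} $f$ is a collection of kernels $f(r)$, $|r|\le N/L$, of a common degree, where $f(r)$ has momentum $r$. We put $[f]_0=\sup_r\|f(r)\|$ and $[f]_-=\sup_r\|f(r)\|_{-1}/\la r\ra$. Define
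\[
(\cT f)(r)=-\ii\lambda(w\cdot r)\sum_{p\in\cW(r)}\frac{z_{r-p}\,f(p)}{\Omega_p},\qquad
v_1(r)=z_r,\quad v_2=\tfrac12\cT v_1,\quad v_{j+1}=\cT v_j\ \ (j\ge2).
\]
Each step splits the highest mode into two much higher ones, and divides by the renormalised dissipation at their frequency, as in \cite{CGT}. For $j\ge2$, the component of degree $j$ of $\cL^0\sum_iv_i$ is
\[
E_j=\cA^0_+v_{j-1}+\cS^0v_j+\cA^0_-v_{j+1}.
\]

\begin{lemma}\label{l:free}
Let $j\ge2$.
\begin{itemize}
\item[(a)] $[v_j]_0\le C/L$ and $[E_j]_-\to0$.
\item[(b)] $\cS^0v_1(k)+\cA^0_-v_2(k)=-(k\cdot Dk+o(1))z_k$.
\item[(c)] Up to a family with tiny $[\cdot]_-$, we have $E_2(r)=-\ii\lambda\sum_p\eta(r,p)z_pz_{r-p}$. Here $\eta(r,p)=\gamma(p,r-p)$ for $p\notin\cW(r)$, and $\eta(r,p)=O(\epsilon|r|)$ for $p\in\cW(r)$.
\item[(d)] $\|v_j(k)\|_1^2\le C_kC_0^{\,j}/(j-1)!$, with $C_k$ and $C_0$ independent of $j$.
\end{itemize}
\end{lemma}

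\begin{proof}
\emph{Step 1: products.} Let $f_p$ and $f'_p$ have fixed degrees, and momenta $p$ and $r-p$. The tensor products $f_p\otimes f'_p$ have disjoint Fourier supports, and symmetrisation is a contraction. The weight $(1+\sum_a\omega_{q_a})^{-1}$ only increases when terms are dropped from the sum. Hence
\begin{equation}\label{e:prod}
\Big\|\sum_pf_pf'_p\Big\|^2\le C\sum_p\|f_p\|^2\|f'_p\|^2,\qquad
\Big\|\sum_pf_pf'_p\Big\|_{-1}^2\le C\sum_p\|f_p\|_{-1}^2\|f'_p\|^2 .
\end{equation}
Since $\Omega_p\ge|p|^2$ and $\lambda^2\sum_{0<|p|\le N}|p|^{-2}\le C$, we get
\begin{equation}\label{e:T}
[\cT f]_0\le CL^{-1}[f]_0,\qquad[\cT f]_-\le C[f]_- .
\end{equation}
In particular $[v_j]_0\le C/L$ for $j\ge2$.

\emph{Step 2: commutators.} We claim that
\begin{equation}\label{e:comm}
[\cB\cT f-\cT\cB f]_-\le C[f]_0\qquad\text{for }\cB\in\{\cS^0,\cA^0_+,\cA^0_-\}.
\end{equation}
The first two operators are derivations. For them the commutator is $-\ii\lambda(w\cdot r)\sum_p\Omega_p^{-1}(\cB z_{r-p})f(p)$. We have $\|\cB z_{r-p}\|_{-1}\le C|p|$ by Lemma \ref{l:chaos}(a), so \eqref{e:prod} gives the claim. For the third operator,
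\[
\cA^0_-(z_qf(p))-z_q\cA^0_-f(p)=-2\ii\lambda\sum_{p'}\gamma(q,p')z_{q+p'}\partial_{p'}f(p).
\]
As $|\gamma(q,p')|^2\le\omega_{q+p'}$, this has $\|\cdot\|_{-1}$ norm at most $C\lambda\|f(p)\|$. Summing over $p$ with the triangle inequality gives the bound $C\lambda^2|r|\sum_p|p|^{-2}[f]_0$, as required.

We also claim that
\begin{equation}\label{e:sym}
[\cA^0_+v_2-\cT\cA^0_+v_1]_-\quad\text{is tiny.}
\end{equation}
Put $\chi_p=\mathbf 1_{\cW(r)}(p)/\Omega_p$, which is even in $p$. At momentum $r$, the difference in \eqref{e:sym} is
\[
-\tfrac12\ii\lambda(w\cdot r)\sum_p(\chi_{p-r}-\chi_p)\,z_{r-p}\,\cA^0_+z_p .
\]
By \eqref{e:prod}, it suffices to show that $\sum_p|p|^2|\chi_{p-r}-\chi_p|^2$ is tiny. If $p$ and $p-r$ both lie in $\cW(r)$, then $|\chi_{p-r}-\chi_p|\le C/(L|p|^2)$. The other $p$ that contribute lie in two shells of width $O(\la r\ra)$ and radius at least $L\la r\ra$. On these shells $\sum|p|^{-2}\le C/L$.

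\emph{Step 3: the diffusivity.} We have $\int_0^{2\pi}(1+(\sd-1)\cos^2\theta)^{-1}d\theta=2\pi/\sqrt\sd$ and $\sd'=1/(2\pi\sqrt\sd)$. Comparing the sum with an integral, and substituting $t=\lambda^2\log(N/|p|)$, we find
\[
\lambda^2\sum_{p\in\cW(r)}\frac1{\Omega_p}=\int_0^{\lambda^2\log(N/\la r\ra)}\frac{dt}{2\pi\sqrt{\sd(t)}}+O(\epsilon)=\sd_r-1+O(\epsilon).
\]
This is uniform in $r$. It also holds when $\cW(r)$ is empty, since then $\log(N/\la r\ra)\le2\log L+O(1)$. Together with \eqref{e:gamma}, it gives
\begin{equation}\label{e:Av2}
\cA^0_-v_2(r)=-\lambda^2(w\cdot r)\sum_{p\in\cW(r)}\frac{\gamma(p,r-p)}{\Omega_p}\,z_r=-\big((\sd_r-1)(w\cdot r)^2+O(\epsilon|r|^2)\big)z_r .
\end{equation}
As $\sd_k\to\sd(\kappa)$, this proves (b).

\emph{Step 4: the errors.} By \eqref{e:comm}, $\cA^0_-v_3=\cT\cA^0_-v_2$ up to a tiny error. By \eqref{e:Av2}, $E_2$ therefore has the form stated in (c), with
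\[
\eta(r,p)=\gamma(p,r-p)-\mathbf 1_{\cW(r)}(p)\,\frac{w\cdot r}{\Omega_p}\Big(\frac{\omega_p+\omega_{r-p}}2+(\sd_p-1)(w\cdot p)^2+O(\epsilon|p|^2)\Big).
\]
On $\cW(r)$ the large bracket equals $\Omega_p(1+O(\epsilon))$, and (c) follows from \eqref{e:gamma}. Next, $1+\omega_p+\omega_{r-p}\ge c(\la r\ra^2+|p|^2)$ and $\sum_{p\notin\cW(r)}(\la r\ra^2+|p|^2)^{-1}\le C\log L$. Hence $[E_2]_-^2\le C\epsilon$. By \eqref{e:comm} and \eqref{e:sym}, $[E_{j+1}-\cT E_j]_-$ is tiny for every $j\ge2$. So (a) follows from \eqref{e:T} by induction.

\emph{Step 5: decay in the degree.} With $p_0=k$, and summing over $p_a\in\cW(p_{a-1})$,
\begin{equation}\label{e:vj}
v_j(k)=\frac12\sum_{p_1,\dots,p_{j-1}}\Big(\prod_{a=1}^{j-1}\frac{-\ii\lambda\,w\cdot p_{a-1}}{\Omega_{p_a}}\,z_{p_{a-1}-p_a}\Big)z_{p_{j-1}} .
\end{equation}
Each coefficient is at most $|k|\,|p_{j-1}|^{-1}\prod_a(\lambda/|p_a|)$ in modulus. Because the frequencies are separated, each monomial consists of distinct variables and has norm one. It arises from at most two sequences $(p_a)$, and its $\|\cdot\|_1$ norm is at most $C|p_{j-1}|$ with $C$ absolute. Therefore
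\[
\|v_j(k)\|_1^2\le C|k|^2\sum_{0<|p_1|<\dots<|p_{j-1}|\le N}\ \prod_a\frac{\lambda^2}{|p_a|^2}\le\frac{C|k|^2}{(j-1)!}\Big(\lambda^2\sum_{0<|p|\le N}|p|^{-2}\Big)^{j-1}.\qedhere
\]
\end{proof}

\subsubsection{Locality and concentration}

Let $\rho(A)$ be the diameter of $A$ in $\T$. We call $F$ \emph{$\ell$-local} if $F(A)=0$ whenever $\rho(A)>\ell$. For a function $m$ of $\rho$, we let $mF$ have the coefficients $m(A)F(A)$. Let $\theta_\ell$ equal $1$ for $\rho\le\ell/2$ and $0$ for $\rho\ge\ell$, and be linear in between.

We write $A\sim A'$ if $A'$ arises from $A$ by moving one point to an empty neighbouring site. Then $|\rho(A)-\rho(A')|\le1/N$, and
\[
\la F,-\cS F\ra=N^2\sum_{\{A,A'\}:A\sim A'}|F(A)-F(A')|^2 .
\]
We estimate $\|mF\|_1$ by means of
\begin{equation}\label{e:leib}
|m(A)F(A)-m(A')F(A')|\le|m(A)|\,|F(A)-F(A')|+|m(A)-m(A')|\,|F(A')| .
\end{equation}
We fix $\ell=L^{-1/4}$.

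\begin{lemma}\label{l:loc}
For $j\ge2$, $\|(1-\theta_\ell)\,\iota v_j(k)\|_1$ is tiny.
\end{lemma}

\begin{proof}
Let $v$ be the unsymmetrised kernel read off from \eqref{e:vj}. We write $\|\cdot\|_2$ for the normalised $L^2$ norm on $\Lambda^j$, and $\nabla^N$ for the discrete gradient multiplied by $N$. By \eqref{e:leib}, the norm in question is at most $C\ell^{-1}(\|\rho\nabla^Nv\|_2+\|v\|_2)$, and $\|v\|_2\le C/L$. It is therefore enough to show that $\|\rho\nabla^Nv\|_2^2\le C/L$.

We have $\rho\le C\sum_{a<a'}\sum_i|e^{2\pi\ii(x_a-x_{a'})_i}-1|$. Multiplication by one of these exponentials shifts some of $p_1,\dots,p_{j-1}$ by a vector of length $2\pi$. The Fourier coefficients of $\nabla^Nv$ are bounded by $C\prod_a(\lambda/|p_a|)$, and these bounds have a bounded sum of squares.

If the shift preserves all the conditions $p_a\in\cW(p_{a-1})$, it changes a coefficient by at most $C/L$ times this bound, because all $|p_a|\ge L$. Otherwise some $p_a$ lies in one of the following shells:
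\begin{itemize}
\item a shell of width $O(1)$ around the radius $L\la k\ra$ or $N/L$;
\item for $a\ge2$, a shell of width $O(L)$ around the radius $L\la p_{a-1}\ra\ge L^2$.
\end{itemize}
On each of them $\sum_{p_a}|p_a|^{-2}\le C/L$. Parseval's identity gives the claim.
\end{proof}

The next lemma is a weighted estimate in the manner of Agmon \cite{Agm}. It is the reason why degree two has to be treated separately.

\begin{lemma}\label{l:agmon}
Let $R$ be $2\ell$-local, with degrees between $3$ and $n$, and with $\|R\|_{-1}\le C$. Let $\Psi=(1-\cS)^{-1}R$. Then $\|\Psi\|$ and $\|(1-\theta_{\sqrt\ell})\Psi\|_1$ are tiny.
\end{lemma}

\begin{proof}
Let $m=\max(1,\rho/2\ell)^\beta$ with $0<\beta\le1$. Then $m=1$ on the support of $R$, and $N|m(A)-m(A')|\le C\beta\,m(A)/\rho(A)$ for $A\sim A'$. Expanding the squares, and then using Lemma \ref{l:chaos}(d), we obtain
\begin{align*}
\|m\Psi\|_1^2&=\operatorname{Re}\la R,m^2\Psi\ra+N^2\sum_{\{A,A'\}:A\sim A'}(m(A)-m(A'))^2\operatorname{Re}\Psi(A)\overline{\Psi(A')}\\
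&\le\|R\|_{-1}\|m\Psi\|_1+C_n\beta^2\|m\Psi\|_1^2 .
\end{align*}
For $\beta$ small, depending on $n$, this bounds $\|m\Psi\|_1$, and hence also $\|m\Psi/\rho\|$. Since $\rho/m\le C\ell^\beta$, the norm $\|\Psi\|$ is tiny. The function $(1-\theta_{\sqrt\ell})/m$ is bounded by $C\ell^{\beta/2}$, and its slope is at most $C\ell^{\beta/2}/\rho$. Applying \eqref{e:leib} to this function and to $m\Psi$ gives the second claim.
\end{proof}

\begin{lemma}\label{l:conc}
Let $F$ have bounded degrees.
\begin{itemize}
\item[(a)] If $\|F\|$ is tiny, then $F$ vanishes. If $\|F\|_1$ is tiny, then $\Gamma F$ vanishes.
\item[(b)] Let $F$ be $\sqrt\ell$-local, and a sum of boundedly many functions, each with a momentum and with bounded $\|\cdot\|_1$ norm. Then $\Gamma F-\nu(\Gamma F)$ vanishes.
\end{itemize}
\end{lemma}

\subsubsection{Proof of Proposition \ref{p:corr}}

\emph{Step 1: truncation.} Fix $n\ge3$ and let $y=\sum_{j\le n}v_j(k)$. At momentum $k$,
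\[
\cL^0y=(\cS^0v_1+\cA^0_-v_2)+\sum_{j=2}^{n+1}E_j-f_n,\qquad f_n=\cS^0v_{n+1}+\cA^0_-v_{n+1}+\cA^0_-v_{n+2}.
\]
By Lemmas \ref{l:chaos}(a) and \ref{l:free}(d), $\|f_n\|_{-1}\le C_k\delta_n$, where $\delta_n=n(C_0^{\,n}/n!)^{1/2}\to0$ and $C_k$ does not depend on $n$. The kernels $y$ and $f_n$ only involve momenta of size at most $4N/L$.

\emph{Step 2: return to the exclusion process.} Let $F$ have degrees at most $n+1$, and let $f$ be its kernel from Lemma \ref{l:chaos}(b). By Lemmas \ref{l:chaos}(c) and \ref{l:free}(a),(b),
\[
\la\cL\iota y+(k\cdot Dk)X_k,F\ra=-\la f_n,f\ra+o(1)\|F\|_1 .
\]
To avoid losing the constant $C_n$ in the main term, we put $f'=(1-\cS^0)^{-1}f_n$ and use Lemma \ref{l:chaos}(c) again:
\[
|\la f_n,f\ra|\le|\la(1-\cS)\iota f',F\ra|+o(1)\|F\|_1\le(C_k\delta_n+o(1))\|F\|_1 .
\]

\emph{Step 3: the decomposition.} Define
\[
G_k=\theta_\ell\sum_{j=2}^n\iota v_j(k),\qquad\tilde R=\cL(X_k+G_k)+(k\cdot Dk)X_k .
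\]
Then $G_{-k}=\overline{G_k}$. By Lemmas \ref{l:loc} and \ref{l:chaos}(b), inserting $\theta_\ell$ changes $\cL\iota y$ by a tiny amount in $\|\cdot\|_{-1}$. So $\|\tilde R\|_{-1}\le C_k\delta_n+o(1)$.

The function $\tilde R$ has momentum $k$ and mean zero. It is $2\ell$-local, because $\cL$ increases diameters by at most $1/N$. Call its components of degree one and two $-\alpha_kX_k$ and $R_k$, and write the rest as $(1-\cS)\Psi_k$. This is \eqref{e:FD}. Since $f_n$ has degrees at least three, Step 2 shows that $\alpha_k\to0$ and $\|R_k\|_{-1}\to0$.

By Lemmas \ref{l:chaos}(c) and \ref{l:free}(c),
\[
\la R_k,\iota(z_pz_{k-p})\ra=-\ii\lambda\big(\eta(k,p)+\eta(k,k-p)\big)+O(L^{-c}\la p\ra).
\]
Here $|\eta(k,p)|\le C|k|$ for all $p$, and $\eta(k,p)=w\cdot k+o(1)$ for bounded $p$. Comparing with \eqref{e:B} gives (ii), with a constant that does not depend on $n$.

\emph{Step 4: concentration.} The norms $\|G_k\|$ and $\|\Psi_k\|$ are tiny, by Lemmas \ref{l:free}(a) and \ref{l:agmon}. So $G_k$ and $\Psi_k$ vanish. Next,
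\[
\Gamma\Psi_k\le2\Gamma(\theta_{\sqrt\ell}\Psi_k)+2\Gamma((1-\theta_{\sqrt\ell})\Psi_k),\qquad\|\Psi_k\|_1\le C_k\delta_n+o(1).
\]
By Lemmas \ref{l:agmon} and \ref{l:conc}, $\Gamma\Psi_k\le C_k\delta_n^2$ outside a negligible event.

Finally, $Y(\varphi)$ is $\ell$-local. By Lemmas \ref{l:free}(d) and \ref{l:loc}, $\limsup_N\|Y(\varphi)\|_1$ is bounded uniformly in $n$. Hence
\[
\nu(\Gamma Y(\varphi))=-2\la\cL Y(\varphi),Y(\varphi)\ra=2\cD(\varphi)+O(\delta_n)+o(1),
\]
with a constant independent of $n$. By Lemma \ref{l:conc}(b), $\Gamma Y(\varphi)$ concentrates around this mean.

\emph{Step 5: removal of the truncation.} For fixed $n$, all assertions of the proposition now hold up to errors $O(\delta_n)$. By polarisation in $\varphi$, there are only countably many of them. Choose an increasing sequence $N_n$ such that, for $N\ge N_n$, the first $n$ assertions hold with errors $O(\delta_n)+1/n$ and with exceptional probabilities at most $N^{-n}$. Using the truncation level $n$ for $N_n\le N<N_{n+1}$ proves the proposition, and with it Theorems \ref{t:main} and \ref{t:intro}. \qed

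\subsection{Proof of the consequences}

\begin{proof}[Proof of Proposition \ref{p:appl} and Theorem \ref{t:wave}]
For $u_t\equiv g$, equation \eqref{e:control} gives $\cD(h)=\frac14\|\nabla\cdot D\nabla g+w\cdot\nabla(g^2)\|_D^2$. The cross term is a multiple of $\int g\,w\cdot\nabla(g^2)=0$, which proves (i).

For $g=a\cos(k\cdot x)$ we have $\cD(g)=\frac12a^2\,k\cdot Dk$ and $w\cdot\nabla(g^2)=-a^2(w\cdot k)\sin(2k\cdot x)$. Theorem \ref{t:wave} then follows from Theorem \ref{t:main} and the lower semicontinuity of $I$.

In (ii), the law of the process has density $e^{su^N_0(g)}/\E e^{su^N_0(g)}$ with respect to $\Prob$. The map $u\mapsto u_0(g)$ is continuous on $\mathbb D$, and $\E e^{2su^N_0(g)}\le e^{Cs}$. By Varadhan's lemma \cite[Section 4.3]{DZ}, the LDP holds with rate $I(u)-u_0(g)+\frac12\|g\|_{L^2}^2$.
\end{proof}

\appendix
\section{Appendix}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:pde}]
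The argument is the classical one for the planar Navier--Stokes equations. By Ladyzhenskaya's inequality $\|u\|_{L^4}^2\le C\|u\|_{L^2}\|u\|_{H^1}$, every $u\in\cX$ lies in $L^4([0,T]\times\T)$. A solution therefore has $\partial_tu\in L^2H^{-1}$, and energy identities are legitimate. Since $\int u\,w\cdot\nabla(u^2)=0$, we get
\[
\frac d{dt}\|u\|_{L^2}^2+\cD(u)\le4\cD(h).
\]
The same bound for the Galerkin approximations gives existence. For two solutions, Ladyzhenskaya's and Young's inequalities give
\[
\frac d{dt}\|u-u'\|_{L^2}^2\le C\big(1+\|u+u'\|_{L^4}^4\big)\|u-u'\|_{L^2}^2+C\cD(h-h').
\]
Uniqueness and continuity follow from Gronwall's lemma.

A level set of $I$ is bounded in $\cX$ and in $H^1(0,T;H^{-1})$. By the Aubin--Lions lemma it is relatively compact in $L^2L^2$ and in $C([0,T];H^{-2})$. Along a convergent sequence we may pass to the limit in \eqref{e:control}, with $u_0$ and $\nabla h$ converging weakly. The cost is weakly lower semicontinuous, so the level set is closed.
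\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mart}]
By stationarity, the expected number of jumps into $B$ up to time $T$ is at most $4TN^4\nu(B)$. This gives (a).

For (b) we may take $F$ real. Let $M$ be its Dynkin martingale, and let $\hat M$ be the Dynkin martingale of $F$ for the reversed process. The decomposition of Lyons and Zheng \cite{LZ} reads
\[
-2\int_0^t\cS F\,dt'=M_t+\hat M_T-\hat M_{T-t}.
\]
Stop each martingale when $\Gamma F$ first exceeds $v$. Its jumps are then at most $\sqrt v/N$, and its bracket is at most $2vT$. Freedman's inequality (see \cite{vdG}) states that a martingale $M$ started at zero, with jumps at most $\Delta$ and bracket at most $V$, satisfies
\begin{equation}\label{e:freed}
\Prob\big(\sup_t|M_t|>a\big)\le2\exp\Big(-\frac{a^2}{2V+2\Delta a}\Big).
\end{equation}
Together with (a), applied to both processes, this gives (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:chaos}]
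(a) We apply Cauchy--Schwarz in one momentum variable, using $\sum_p(1+\omega_p)^{-1}\le C\log N$. This gives the trace inequality
\begin{equation}\label{e:trace}
N^{-2}\sum_b\|a_xa_yf\|^2\le Cn^2\log N\,\|f\|_1^2 .
\end{equation}
Also $N^{-2}\sum_b\|d_bf\|^2\le\|f\|_1^2$. The claim follows from the unrestricted version of \eqref{e:forms} and from duality.

(b) Let $F$ have degree $j$, and let $f$ be its kernel on tuples of distinct points. For every $\mathbf x\in\Lambda^j$ choose a tuple $\pi(\mathbf x)$ of distinct points, each coordinate within $j/N$ of the corresponding coordinate of $\mathbf x$. Take $\pi(\mathbf x)=\mathbf x$ when this is possible. We extend $f$ by $f\circ\pi$ and symmetrise.

Let $\mathbf x,\mathbf x'$ be neighbours, and consider the union of the lattice balls of radius $(3j+2)/N$ around the points of $\mathbf x$. Each connected component of this union has at most $C_j$ sites, and contains equally many points of $\pi(\mathbf x)$ and of $\pi(\mathbf x')$. So at most $C_j$ nearest-neighbour exchanges inside the union carry one set to the other. Each pair $A\sim A'$ is used by at most $C_j$ pairs $\mathbf x,\mathbf x'$. By Cauchy--Schwarz, $\|f\|_1\le C_j\|F\|_1$.

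If $F$ has momentum $k$, projecting $f$ on momentum $k$ changes nothing on distinct tuples and does not increase the norm. The bound on $\cA$ follows from \eqref{e:forms} and \eqref{e:trace}, applied to these extensions.

(c) The restricted and unrestricted forms differ by a sum over the excluded tuples. These are covered by $C_n$ sets, on each of which one variable coincides with another variable or with an endpoint of $b$. In each of their variables, the kernels $f$, $d_bf$ and $a_xa_yf$ are trigonometric polynomials with $O(N^2/L^2)$ modes. For such a polynomial, the supremum of the squared modulus is at most $CN^2/L^2$ times its mean. Restricting one of these kernels to the excluded tuples therefore reduces its norm by a factor $C_n/L$. We conclude by Cauchy--Schwarz, \eqref{e:trace} and $\cA_-=-\cA_+^*$.

(d) Take the kernel $f$ from (b), and fix all variables except $x_2$ and $x_3$. On distinct tuples, the diameter is at least $c(N^{-1}+|x_2-x_1|+|x_3-x_1|)$. We use the Hardy inequality
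\[
\sum_{\mathbf n\in\Z^4}\frac{|f(\mathbf n)|^2}{1+|\mathbf n|^2}\le C\sum_{\mathbf n\in\Z^4}|\nabla f(\mathbf n)|^2
\]
for finitely supported functions (see \cite{KPP}). We apply it to $f$ multiplied by a macroscopic cutoff around $x_2=x_3=x_1$. The cutoff only adds a multiple of $\|f\|^2$, and summing over the other variables gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conc}]
We use Bonami's hypercontractive inequality \cite[Chapter 9]{OD}: a real function with degrees at most $n$ satisfies $\|F\|_{L^q}\le(q-1)^{n/2}\|F\|$ for $q\ge2$. Complex functions are split into real and imaginary parts.

If $\|F\|$ is tiny, Markov's inequality with $q=\log N$ gives $\nu(|F|>a)\le\exp(-c(\log N)^{3/2})$ for large $N$. This is negligible. Now put $\zeta_b=N^2|\nabla_bF|^2$. The case $q=4$ gives $\|\zeta_b\|\le C\nu(\zeta_b)$, and hence $\|\Gamma F\|\le C\|F\|_1^2$. As $\Gamma F$ has bounded degrees, this proves (a).

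In (b), translation invariance gives $\nu(\zeta_b)\le CN^{-2}$, so $\|\zeta_b\|\le CN^{-2}$. The variable $\zeta_b$ only depends on the spins within distance $2\sqrt\ell$ of $b$. It is therefore independent of all but $CN^2\ell$ of the others. So $\Gamma F$ has variance at most $C\ell$, which is tiny, and (a) applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Agm} S. Agmon. \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press, 1982.
\bibitem{BL} J. Beltr\'an and C. Landim. A lattice gas model for the incompressible Navier--Stokes equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44, 2008.
\bibitem{CGT} G. Cannizzaro, M. Gubinelli and F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. arXiv:2304.05730.
\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. Preprint, 2025.
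\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, 1998.
\bibitem{EMY} R. Esposito, R. Marra and H.-T. Yau. Diffusive limit of asymmetric simple exclusion. \emph{Rev. Math. Phys.} 6, 1994.
\bibitem{GQ} F. Gao and J. Quastel. Moderate deviations from the hydrodynamic limit of the symmetric exclusion process. \emph{Sci. China Ser. A} 46, 2003.
\bibitem{vdG} S. van de Geer. Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes. \emph{Ann. Statist.} 23, 1995.
\bibitem{GHW} B. Gess, D. Heydecker and Z. Wu. Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality. Preprint, 2023.
\bibitem{JLT} M. Jara, C. Landim and K. Tsunoda. Derivation of viscous Burgers equations from weakly asymmetric exclusion processes. arXiv:1902.08016.
\bibitem{KPP} M. Keller, Y. Pinchover and F. Pogorzelski. Optimal Hardy inequalities for Schr\"odinger operators on graphs. \emph{Comm. Math. Phys.} 358, 2018.
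\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{KOV} C. Kipnis, S. Olla and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42, 1989.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244, 2004.
\bibitem{LY} C. Landim and H.-T. Yau. Fluctuation--dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Related Fields} 108, 1997.
\bibitem{LZ} T. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem{Mar} M. Mariani. A $\Gamma$-convergence approach to large deviations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 18, 2018.
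\bibitem{Mou} Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{QY} J. Quastel and H.-T. Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. \emph{Ann. of Math.} 148, 1998.
\bibitem{RV} M. Rudelson and R. Vershynin. Hanson--Wright inequality and sub-Gaussian concentration. \emph{Electron. Commun. Probab.} 18, 2013.
\bibitem{Yau} H.-T. Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. \emph{Ann. of Math.} 159, 2004.
\bibitem{Zhao} L. Zhao. Moderate deviation principles for the WASEP. arXiv:2405.16151.
\end{thebibliography}

\end{document}
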